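# Smooth conjugacy classes of generalized interval exchanges are manifolds for almost every rotation number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goncharuk, Gorbovickis and Yampolsky showed that smooth conjugacy classes of analytic generalized interval exchange transformations (GIETs) are locally submanifolds, for rotation numbers of bounded type and small boundary. We prove the manifold statement for almost every rotation number and for every boundary with zero sum, however large. The result is global, and it holds in finite smoothness as well as in the analytic category. In particular we solve Problem 1 of Marmi, Moussa and Yoccoz.

## 1. Introduction

### 1.1. Setting

Fix irreducible combinatorial data on $d\ge2$ letters, with genus $g$ and $s$ singularities, so that $d=2g+s-1$. Put
$$d^*=(d-1)+(g-1)=3g-3+s .$$

A $C^r$ GIET $T$ maps each interval $I_\alpha$ of a partition of $[0,1)$ onto an interval of a second partition. Each branch extends to an increasing $C^r$ diffeomorphism of the closures. The map is determined by the vector $a(T)\in\mathbb R^{2d-2}$ of interior endpoints of the two partitions and by its *profiles* $\phi_\alpha\in\mathrm{Diff}^r_+[0,1]$, the affinely rescaled branches. In these coordinates GIETs form a Banach manifold $\mathcal X^r$. Conjugacies are always increasing and match the labelled partitions.

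Let $NT=D\log DT$, and let $\partial$ be the boundary operator of [MMY], recalled in §2. The *boundary* $b=\partial\log DT\in\mathbb R^s$ is a $C^1$ conjugacy invariant. The sum of its entries is the total nonlinearity $c(T)=\int NT$. Maps with boundary $b$ form a submanifold $\mathcal X^r_b$ of codimension $s$.

We write $\mathcal M$ for the complex Banach manifold of analytic GIETs of [GGY]. Its elements have complex endpoints, and their branches are holomorphic on a fixed neighbourhood of $[0,1]$ and continuous on its closure. Let $\mathcal M_b$ be the part with boundary $b$. By *real points* of $\mathcal M$ we mean those that are GIETs in the above sense.

Let $\mathcal R$ be Rauzy–Veech renormalization. For a standard interval exchange (IET) $T_*$ without connections, put
$$W^r_b=\Big\{T\in\mathcal X^r_b:\ T\text{ has the Rauzy path of }T_*,\ \ \liminf_{j\to\infty}\|\log D\mathcal R^jT\|_\infty<\infty\Big\}.$$

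### 1.2. Previous results

* Marmi, Moussa and Yoccoz [MMY] treat almost every $T_*$ and conjugacies of class $C^r$ with $r\ge2$. Among $C^{r+3}$ *simple deformations* (maps equal to $T_*$ near the endpoints of the $I_\alpha$), the local conjugacy class is a $C^1$ submanifold of codimension $(g-1)(2r+1)+s$. See also [FMM]. Their Problem 1 asks for the case $r=1$, with $C^4$ deformations and codimension $d^*$. Their Problem 3 asks whether conjugacy classes are properly embedded.
* Ghazouani [Gh] proved that the local $C^1$ class is a $C^1$ submanifold of the space of $C^3$ maps, for $T_*$ of hyperbolic periodic type.
* Goncharuk, Gorbovickis and Yampolsky [GGY] assume that $T_*$ lies in a compact $\mathcal R$-invariant set and has a uniformly hyperbolic slope cocycle. For small $b$ they obtain local analytic submanifolds of $\mathcal M_b$ of codimension $d^*$. The real points of such a submanifold are mutually $C^{1+\kappa}$ conjugate. Its complex points are quasiconformally conjugate on invariant quasiarcs.
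* For almost every $T_*$, Ghazouani and Ulcigrai [GU1, GU2] (for $b=0$) and Berk and Trujillo [BT] (for $\sum b_j=0$) derive smooth conjugacy from a priori bounds for $C^3$ maps. They do not obtain a manifold structure.

So, to my knowledge, in genus $g\ge2$ the manifold structure of $C^1$ classes was known only for a null set of rotation numbers.

### 1.3. Results

In §2 we define a condition (D), which holds for almost every IET. We also define a special case, *bounded type*, which includes the IETs of [GGY].

**Theorem A.** *Let $T_*$ satisfy (D), and let $b\in\mathbb R^s$ be any vector with $\sum b_j=0$.*

1. *For $r>2$, the set $W^r_b$ is the whole $C^1$ conjugacy class in $\mathcal X^r$ of an affine interval exchange $G_b$, where $G_0=T_*$. Along the times in (D), the renormalizations of any two of its elements approach each other exponentially fast.*
2. *If $\ell\ge1$ is an integer and $r>\ell+2$, then $W^r_b$ is a closed embedded $C^\ell$ submanifold of $\mathcal X^r_b$ of codimension $d^*$. The conjugacy $h_T\in C^1[0,1]$ from $G_b$ to $T$ is a $C^\ell$ function of $T\in W_b^r$.*
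3. *The real points of $\mathcal M_b$ in this class form a nonempty real-analytic submanifold of codimension $d^*$. Near each of its points $F$, it is the real slice of a complex submanifold of $\mathcal M_b$. Every $T$ in that complex submanifold has an invariant $C^1$ arc from $0$ to $1$ on which it is $C^1$ conjugate to $F$. The conjugacy depends holomorphically on $T$.*
4. *If $b=0$, or if $T_*$ has bounded type, all these conjugacies are $C^{1+\kappa}$, with $\kappa>0$ locally uniform.*

**Corollary B** (Problem 1 of [MMY]). *For almost every $T_*$ and every $r>3$, in particular for $r=4$, the $C^r$ simple deformations that are $C^1$ conjugate to $T_*$ form, near $T_*$, a $C^1$ submanifold of codimension $3g-3+s$. The conjugacies are automatically $C^1$-close to the identity.*

Here simple deformations are required to equal $T_*$ on a fixed, sufficiently small neighbourhood of the endpoints.

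For bounded type we also allow nonzero total nonlinearity. In contrast to [GGY], only $\sum b_j$ has to be small.

**Theorem C.** *Let $T_*$ have bounded type. For every $b\in\mathbb R^s$ there is $G_b\in W_b^r$ with entire branches and $\|\log DG_b\|_{BV}\le C|b|$.*

*Given $R>0$ and $0<\nu<1$, there is $\varepsilon>0$ with the following property. Let $r>\ell+2+\nu$, and let $F\in W^r_b$ satisfy $\|\log DF\|_{BV}<R$ and $|\sum b_j|<\varepsilon$. Then $F$ lies on a local $C^\ell$ submanifold of $\mathcal X^r_b$ of codimension $d^*$ consisting of maps $C^{1+\kappa}$ conjugate to $F$. This submanifold contains every map near $F$ that is conjugate to $F$ by a diffeomorphism $C^{1+\nu}$-close to the identity. If $F\in\mathcal M$, the analytic and complex statements of Theorem A(3) hold for this submanifold, with $C^{1+\kappa}$ arcs and conjugacies.*

For $r\ge3$, Theorem A(1) is essentially contained in [GU1, BT], and the real case $b=0$ of A(4) is in [GU2]. We prove them again because we need uniform constants. The new results are A(2), A(3), the smoothness of the complex arcs, Corollary B, and Theorem C for large boundaries or finite smoothness. Theorem A(2) also answers the $C^1$ version of Problem 3 of [MMY].

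We do not treat the endpoint $r=3$ of A(2), or $\sum b_j\neq0$ for unbounded type. We make no claim about hyperbolicity of $D\mathcal R$, which our proof does not use.

**Method.** We apply the ordinary implicit function theorem to $u=\log Dh$. For unbounded type, the usual Hölder estimates for the cohomological equation lose regularity. We avoid this loss by means of Lemma 5. It shows that averages of $fe^u$ along Rohlin towers decay at a rate *independent of the modulus of continuity of $u$*, provided $u\circ F-u$ has bounded variation.

## 2. The Diophantine condition

"Piecewise" means on the closure of each continuity interval. We write $\operatorname{Var}\varphi$ for the sum of the variations on these intervals, and $\|\varphi\|_{BV}=\|\varphi\|_\infty+\operatorname{Var}\varphi$.

Choose Rauzy–Veech times $0=j_0<j_1<\cdots$. Let $F$ be a GIET with the Rauzy path of $T_*$. Let $F_n:I^n\to I^n$ be its unrescaled induced map after $j_n$ steps, with continuity intervals $I^n_\alpha$ and return times $q^n_\alpha$. The *floors* $F^iI^n_\alpha$, $0\le i<q^n_\alpha$, form a partition $\mathcal P_n$ of $[0,1)$ arranged in $d$ towers. Put
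$$S_n\varphi=\sum_{i<q^n_\alpha}\varphi\circ F^i\quad\text{on }I^n_\alpha .$$
Then $\operatorname{Var}S_n\varphi$ is nonincreasing in $n$, and $S_n\log DF=\log DF_n$.

Identify piecewise constant functions with $\mathbb R^d$, with the sup norm. On these functions, passing from level $n$ to level $n+1$ is given by a nonnegative integer matrix $A_n$. Put $A_{k,n}=A_{n-1}\cdots A_k$ for $k\le n$, and $A_{k,n}=A_{n,k}^{-1}$ for $k>n$.

The $2d$ endpoints of the intervals $I_\alpha$ fall into $s$ cycles, one for each singularity. The entry $(\partial\varphi)_j$ is the sum of the values of $\varphi$ along the $j$-th cycle, with sign $+$ at right endpoints and $-$ at left endpoints. We use the following facts from [MMY, §3.1].

* $\partial S_n\varphi=\partial\varphi$.
* $\partial(u\circ F-u)=0$ if $u$ is continuous on $[0,1]$.
* $\partial$ maps $\mathbb R^d$ onto $\{\sum b_j=0\}$. Its kernel $H_n$ at level $n$ is the $2g$-dimensional symplectic part of the cocycle.

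**Condition (D).** There are times $j_n$, numbers $\theta>0$ and $K_n\ge1$, and invariant splittings $H_n=H_n^-\oplus H_n^+$ into $g$-dimensional spaces, with projections $P_n^\pm$, such that:

* **(D1)** $A_n$ has positive entries, $\|A_n\|\le K_n$, and $\log\|A_{0,n}\|=O(n)$.
* **(D2)** $\|A_{k,n}P_k^-\|\le K_ke^{-\theta(n-k)}$ for $n\ge k$, and $\|A_{k,n}P_k^+\|\le K_ke^{-\theta(k-n)}$ for $n\le k$.
* **(D3)** $\log K_n=o(n)$ and $|\log(K_{n+1}/K_n)|\le\theta/4$. For some $K$, the set $\mathcal G=\{n:K_n\le K\}$ has positive lower density.

Put $\tau(m,n)=\#(\mathcal G\cap[m,n))$. Then $\tau(0,n)\ge\sigma n-C$ for some $\sigma>0$.

We say that $T_*$ has *bounded type* if (D) holds with $K_n\equiv K$. The IETs of [GGY] have this property, with $j_n=nL$ for large $L$. Indeed, compactness gives (D1). Uniform hyperbolicity on the zero-mean hyperplane of $H_n$ is their hypothesis, and the quotient line is uniformly expanded. The stable and unstable dimensions agree because the cocycle is symplectic.

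**Lemma 1.** *Almost every IET satisfies (D).*

*Proof.* The Zorich acceleration has an ergodic invariant probability measure equivalent to Lebesgue measure, and its cocycle is log-integrable [Zo]. On the symplectic part it has $g$ positive and $g$ negative exponents [Fo].

Pass to the natural extension and fix a finite Rauzy path with positive matrix. By aperiodicity, the set of points whose path begins with this one has a subset of positive measure whose return times exceed the length of the path. Induce on this subset. The induced system is ergodic, and its cocycle is positive, log-integrable and hyperbolic.

Let $\theta$ be smaller than its least positive exponent. At a point $\xi$, let $C(\xi)\ge1$ be the best constant in the bound for the one-step matrix and in the two bounds (D2). By Oseledets' theorem, $\log C(\xi_n)=o(|n|)$ along almost every orbit $(\xi_n)$. Put
$$K_n=\sup_{j\in\mathbb Z}C(\xi_{n+j})e^{-\theta|j|/4}.$$
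Then (D1)–(D3) hold, the density statement by Birkhoff's theorem.

Almost every orbit enters the inducing set. Take $j_1$ to be its second entrance time, pull the splitting back to level $0$, put $K_0=K_1$, and multiply all $K_n$ by a constant. ∎

From now on $T_*$ satisfies (D), and all constants may depend on $T_*$.

## 3. Birkhoff sums and geometry

In this section $F$ is any GIET with the Rauzy path of $T_*$. The next lemma is a version of the correction procedure of [MMY0] and the shadowing argument of [GU1].

**Lemma 2.** *There is a linear map $\Xi$ from piecewise continuous functions of bounded variation to $H_0^+$ such that, with $v_k=|\partial\varphi|+\operatorname{Var}S_k\varphi$,*
$$\|S_n\varphi-A_{0,n}\Xi\varphi\|_\infty\le Ce^{-\theta n}\|\varphi\|_\infty+CK_n^2\sum_{k\ge0}e^{-\theta|n-k|/2}v_k. \tag{1}$$
*It has the following properties.*

(a) *$|\Xi\varphi|\le C\|\varphi\|_{BV}$, and $\Xi$ is continuous under uniform convergence with bounded variations.*

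(b) *On $\mathbb R^d$ the map $\Xi$ does not depend on $F$. On $H_0$ it equals $P_0^+$.*

(c) *If $\Xi\varphi=0$, then $\|S_n\varphi\|_\infty\le CK_n^2\|\varphi\|_{BV}$. Otherwise $\|S_n\varphi\|_\infty\ge e^{\theta n/2}$ for large $n$.*

*Proof.* Take the vector of values of $S_n\varphi$ at the left endpoints of the $I^n_\alpha$. It is within $v_n$ of $S_n\varphi$, so its boundary is $O(v_n)$. Let $\omega_n$ be its orthogonal projection to $H_n$. Since there are finitely many combinatorial data, $\|S_n\varphi-\omega_n\|_\infty\le Cv_n$.

Put $e_0=\omega_0$ and $e_{k+1}=\omega_{k+1}-A_k\omega_k$. Then $|e_0|\le C\|\varphi\|_\infty$ and $|e_{k+1}|\le CK_kv_k$. Define $\Xi\varphi=\sum_{k\ge0}A_{k,0}P_k^+e_k$. We have
$$\omega_n-A_{0,n}\Xi\varphi=\sum_{k\le n}A_{k,n}P^-_ke_k-\sum_{k>n}A_{k,n}P_k^+e_k .$$
Now (1) follows from (D2) and the inequality $K_kK_{k+1}\le CK_n^2e^{\theta|n-k|/2}$.

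Part (a) follows from $v_k\le C\|\varphi\|_{BV}$ and dominated convergence. Part (b) is immediate from the definition. Part (c) follows from (1) and $|A_{0,n}\Xi\varphi|\ge K_n^{-1}e^{\theta n}|\Xi\varphi|$. ∎

If $j_n\le j<j_{n+1}$, then $\|\log DF_{n+1}\|_\infty\le K_n\|\log D\mathcal R^jF\|_\infty$. Hence, by (c), for $F\in\mathcal X^r$ with the path of $T_*$,
$$F\in W^r_b\iff \partial\log DF=b\ \text{ and }\ \Xi\log DF=0. \tag{2}$$

By (b), the map $(\partial,\Xi):\mathbb R^d\to\{\sum b_j=0\}\times H_0^+$ is onto, with kernel $H_0^-$. So if $\sum_j(\partial\varphi)_j=\sum_j b_j$, there is $\omega\in\mathbb R^d$, depending linearly on $(b-\partial\varphi,\Xi\varphi)$, such that
$$\partial(\varphi+\omega)=b,\qquad \Xi(\varphi+\omega)=0. \tag{3}$$

**Lemma 3.** *For each $R$ there is $p>0$ with the following property. Let $\varphi$ be real, with $\|\varphi\|_{BV}\le R$ and $\Xi\varphi=0$, and let $n\in\mathcal G$. Let $\mu$ be a probability measure such that*
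$$\mu(FB)=\int_Be^\varphi\,d\mu \tag{4}$$
*for all Borel subsets $B$ of non-top floors of $\mathcal P_{n+2}$. Then $\mu(I^{n+1})\ge p\,\mu(I^n)$. Moreover, if $J'\in\mathcal P_{n+1}$ lies in $J\in\mathcal P_n$, then*
$$0<p\,\mu(J)\le\mu(J')\le(1-p)\mu(J).$$

*Proof.* Since $n\in\mathcal G$, the quantities $S_n\varphi$, $A_n$ and $A_{n+1}$ are uniformly bounded. So $I^n$ contains boundedly many floors of $\mathcal P_{n+2}$, and each has measure comparable to that of the base of its tower.

Because $A_{n+1}>0$, every $J'\in\mathcal P_{n+1}$ contains a floor from every tower of $\mathcal P_{n+2}$. Hence $\mu(J')\ge p'\mu(I^n)$ for $J'\subset I^n$, with $p'=p'(R)>0$. Also $\mu(I^n)>0$ by (4).

Moving up a tower of $\mathcal P_n$ changes ratios of measures by a factor at most $e^{\operatorname{Var}\varphi}$. This gives the lower bound. The upper bound follows because $A_n>0$, so that $J$ contains at least two floors of $\mathcal P_{n+1}$. ∎

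**Lemma 4.** *For every $b\in\mathbb R^s$ there is $G_b\in W_b^r$ with $\log DG_b(x)=cx+\omega_\alpha$ on $I_\alpha$, where $c=\sum b_j$ and $|\omega|\le C|b|$.*

*Proof.* We work over $F=T_*$. For a continuous nondecreasing surjection $h$ of $[0,1]$, use (3) to define $\varphi_h=ch+\omega(h)$ with $\partial\varphi_h=b$ and $\Xi\varphi_h=0$. By Lemma 2(a), $\|\varphi_h\|_{BV}\le C|b|$, and $h\mapsto\varphi_h$ is continuous for the sup norm. Take $p$ from Lemma 3 for this bound.

Let $\mathcal H$ be the set of those $h$ with $|h(J)|\le(1-p)^{\tau(0,n)}$ for all $n$ and all $J\in\mathcal P_n$. It is convex and compact, and it contains the identity. Let $\Theta(h)$ be the set of elements of $\mathcal H$ whose Stieltjes measure satisfies (4) for $\varphi_h$ and all $B$. The correspondence $\Theta$ has convex values and closed graph.

We claim that $\Theta(h)\ne\emptyset$. Let $\mu_m$ be the probability measure on the points $T_*^i0$ preceding the first return of $0$ to $I^m$, with weights proportional to $\exp\sum_{j<i}\varphi_h(T_*^j0)$. By Lemma 3, $\mu_m(J)\le(1-p)^{\tau(0,n)}$ for $J\in\mathcal P_n$ and $n<m$. So the largest atom of $\mu_m$ tends to $0$, and any weak limit has its distribution function in $\mathcal H$. Relation (4) fails for $\mu_m$ only at the two ends of the orbit segment, so it holds in the limit.

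The Kakutani–Fan–Glicksberg theorem now gives $h\in\Theta(h)$. By Lemma 3, $dh$ charges every floor, so $h$ is a homeomorphism. By (4), the map $G_b=hT_*h^{-1}$ satisfies $\log DG_b\circ h=\varphi_h$. It belongs to $W_b^r$ by Lemma 2(c). ∎

## 4. Mixing with a rough density

In §§4–5 we fix $0<\nu<1$ and a map $F\in W^2_b$ with $\|\log DF\|_{BV}\le R$. *All constants depend only on $T_*$, $R$ and $\nu$.*

Apply Lemma 3 to Lebesgue measure and $\varphi=\log DF$. For $J'\in\mathcal P_n$ inside $J\in\mathcal P_m$ we get
$$|J'|\le\eta_{m,n}|J|,\qquad \eta_{m,n}:=(1-p)^{\tau(m,n)}. \tag{5}$$
So the mesh of $\mathcal P_n$ tends to $0$. Matching floors gives a topological conjugacy between $F$ and $T_*$. In particular, all forward orbits of $F$ are dense.

For $m\le n$ and a function $\psi$ on $I^m$, put
$$\mathcal L_{m,n}\psi(x)=\sum_j\psi(F_m^jx)\,DF_m^j(x),\qquad x\in I^n,$$
where $j\ge0$ runs over the times before the first return to $I^n$. These operators preserve integrals and do not increase the $L^1$ norm. Also $DS_n\varphi=\mathcal L_{0,n}D\varphi$.

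A *column* of level $n$ is a set $\{F^ix:0\le i<q_\alpha^n\}$ with $x\in I^n_\alpha$. Let $E_nf$ be the function equal to $\mathcal L_{0,n}f(x)/\mathcal L_{0,n}1(x)$ on this column. Then $E_n$ is the conditional expectation, for Lebesgue measure, on the $\sigma$-algebra of unions of columns. These $\sigma$-algebras decrease with $n$, and $E_0$ is the identity. For piecewise absolutely continuous $\varphi$,
$$\operatorname{Var}S_n\varphi=\|\mathcal L_{0,n}D\varphi\|_1=\|E_nD\varphi\|_1. \tag{6}$$

**Lemma 5.** *There are $\varepsilon_0,\gamma>0$ and $\rho\in[1-p,1)$ with the following properties.*

(a) *Let $u:[0,1]\to\mathbb C$ be continuous, with $\|u\|_\infty\le\varepsilon_0$ and $\operatorname{Var}(u\circ F-u)\le1$. If $\int fe^u=0$, then*
$$\|E_n(fe^u)\|_2\le Ce^{-\gamma n}\|f\|,$$
*where $\|f\|$ is either the piecewise $C^\nu$ norm or the $BV$ norm.*

(b) *If $f$ is constant on each floor of $\mathcal P_m$ and $\int f=0$, then $\|E_nf\|_2\le C\rho^{\tau(m,n)/2}\|f\|_\infty$ for $n\ge m$.*

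*Proof.* We combine inequalities of Lasota–Yorke type and of Doeblin type. For $\psi$ on $I^m$ put
$$[\psi]_m=\sum_\alpha|I^m_\alpha|\operatorname{Var}(\psi|I^m_\alpha),\qquad \mathcal L^u_{m,n}\psi=e^{-u}\mathcal L_{m,n}(e^u\psi)=\sum_j(\psi\circ F_m^j)\,e^{\chi_j},$$
where $\chi_j=\log DF_m^j+u\circ F_m^j-u$. The operators $\mathcal L^u_{m,n}$ compose, and they preserve the condition $\int\psi e^u=0$.

*Variation.* On $I^n_\alpha$, the function $\chi_j$ is a Birkhoff sum of $\log DF+u\circ F-u$ along disjoint floors. So its variation is at most $R+1$. With $J=F_m^jI^n_\alpha$, it follows that both the supremum and the variation of $e^{\chi_j}$ are at most $C|J|/|I^n_\alpha|$.

Use $|J|\sup_J|\psi|\le\int_J|\psi|+|J|\operatorname{Var}(\psi|J)$ and sum over the floors $J\in\mathcal P_n$ in $I^m$. This gives
$$[\mathcal L^u_{m,n}\psi]_n\le C_1\Big(\|\psi\|_1+\sum_J|J|\operatorname{Var}(\psi|J)\Big)\le C_1\big(\|\psi\|_1+\eta_{m,n}[\psi]_m\big). \tag{7}$$

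*Contraction in $L^1$.* Suppose $m\le n-1$ and $n-1\in\mathcal G$. Let $J\subset I^m$ be a floor of $\mathcal P_{n-1}$ in the tower over $I^{n-1}_\beta$. By bounded distortion, $\mathcal L_{m,n-1}1_J\ge e^{-R}|J|/|I^{n-1}|$ on $I^{n-1}_\beta$.

Since $A_{n-1}>0$, each point of $I^n$ visits $I^{n-1}_\beta$ before returning to $I^n$. It does so within $K$ iterates of $F_{n-1}$, and $\log DF_{n-1}$ is uniformly bounded. Also $|I^n|\ge p|I^{n-1}|$. Therefore, for a uniform $p_1\in(0,1)$,
$$\mathcal L_{m,n}1_J=p_1\frac{|J|}{|I^n|}+r_J\ \text{ on }I^n,\qquad r_J\ge0,\qquad\int r_J=(1-p_1)|J|.$$
Replacing $\psi$ by its averages on these floors changes it by at most $\eta_{m,n-1}[\psi]_m$ in $L^1$. Hence
$$\|\mathcal L_{m,n}\psi\|_1\le(1-p_1)\|\psi\|_1+\Big|\int\psi\Big|+\eta_{m,n-1}[\psi]_m .$$
If $\int\psi e^u=0$, then both $|\int\psi|$ and $\|(\mathcal L^u_{m,n}-\mathcal L_{m,n})\psi\|_1$ are at most $(e^{2\varepsilon_0}-1)\|\psi\|_1$. So for small $\varepsilon_0$,
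$$\|\mathcal L^u_{m,n}\psi\|_1\le(1-p_1/2)\|\psi\|_1+\eta_{m,n-1}[\psi]_m. \tag{8}$$

*Iteration.* Put $t=p_1/(4C_1)$. By (7) and (8), on functions with $\int\psi e^u=0$ the norm $\|\psi\|_1+t[\psi]$ contracts by the factor $1-p_1/4$ whenever $n-1\in\mathcal G$ and $\eta_{m,n-1}\le t/2$.

Cut a general interval $[m,n]$ into blocks of this kind, each containing the same fixed number of elements of $\mathcal G$, and one remainder. On the remainder the operator is uniformly bounded, by (7) and its $L^1$ bound. We obtain
$$\|\mathcal L_{m,n}(\psi e^u)\|_1\le C\rho^{\tau(m,n)}\big(\|\psi\|_1+[\psi]_m\big)\qquad\text{if }\int\psi e^u=0. \tag{9}$$

With $m=0$, this gives exponential decay of $\|E_n(fe^u)\|_1$ for $f\in BV$. A function $f$ of $C^\nu$ norm $1$ is uniformly within $Cz^\nu$ of a step function $\psi$ with $\|\psi\|_{BV}\le C/z$ and $\int\psi e^u=0$, for any $0<z\le1$. Taking $z=\rho^{\sigma n/2}$ gives exponential decay in this case too. The inequality
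$$\|E_ny\|_2^2\le\|y\|_\infty\|E_ny\|_1 \tag{10}$$
then proves (a).

For (b), the first inequality in (7) gives $[\mathcal L_{0,m}f]_m\le C_1\|f\|_1$. Apply (9) with $u=0$ and $\psi=\mathcal L_{0,m}f$, and then (10). ∎

## 5. The cohomological equation

Fix $\delta>0$ with $2\delta<\min(\theta,\gamma,-\log\rho)$. Define the Banach space
$$Y=Y_\delta=\Big\{y\in L^2:\ \|y\|_Y=\sum_{n\ge0}e^{\delta n}\|E_ny\|_2<\infty\Big\},$$
and define $Y_{2\delta}$ in the same way. Their elements have zero mean. Since $E_kE_n=E_{\max(k,n)}$, we have three elementary facts:

* $I-E_n$ is bounded from $L^2$ to $Y_{2\delta}$;
* $E_ny\to0$ in $Y$ for each $y\in Y$;
* $\|E_n\|_{Y_{2\delta}\to Y}\le Ce^{-\delta n}$.

Let $\mathcal U$ be the space of continuous functions $u$ on $[0,1]$ with zero mean such that $u\circ F-u$ is piecewise absolutely continuous and
$$\Delta u:=D(u\circ F-u)\in Y.$$
It is a Banach space with norm $\|u\|_{\mathcal U}=\|u\|_\infty+\|\Delta u\|_Y$. We use both the real spaces and their complexifications. Write $\operatorname{osc}_nu$ for the largest oscillation of $u$ on a floor of $\mathcal P_n$.

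We use the following form of the Gottschalk–Hedlund theorem [MMY, §3]. *If a piecewise continuous function has uniformly bounded Birkhoff sums over an IET without connections, then it is the coboundary of a function continuous on $[0,1]$.* By topological conjugacy, this holds over $F$ as well.

**Lemma 6.**

(a) *Let $\varphi$ be piecewise absolutely continuous, with $D\varphi\in Y$. Then $\varphi=u\circ F-u$ for some $u\in\mathcal U$ if and only if $\partial\varphi=0$ and $\Xi\varphi=0$. The solution is unique, and $\|u\|_{\mathcal U}\le C(\|\varphi\|_\infty+\|D\varphi\|_Y)$.*

(b) *The operator $\Delta:\mathcal U\to Y$ has a $g$-dimensional kernel and a right inverse $Q$ with $\|Q\|\le C$.*

(c) *There is $\delta_1>0$ such that $\operatorname{osc}_nu\le Ce^{-\delta_1n}\|u\|_{\mathcal U}$. In particular, the inclusion $\mathcal U\subset C^0$ is compact.*

(d) *Smooth functions with zero mean are dense in $Y$.*

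*Proof.* (a) Necessity follows from the properties of $\partial$ and from Lemma 2(c). For sufficiency put $y_k=\|E_kD\varphi\|_2$ and $\beta_n=\|S_n\varphi\|_\infty$, and normalize so that $\|\varphi\|_\infty+\|D\varphi\|_Y=1$. By (1) and (6),
$$\beta_n\le Ce^{-\theta n}+CK_n^2\sum_ke^{-\theta|n-k|/2}y_k\le CK_n^2e^{-\delta n}. \tag{11}$$

An orbit segment of $F_k$ consists of an orbit segment of $F_{k+1}$ and at most $2K_k$ further steps. Hence all Birkhoff sums of $S_n\varphi$ over $F_n$ are bounded by $2\sum_{k\ge n}K_k\beta_k$, which is finite. Taking $n=0$ gives a continuous solution $u$. Density of orbits gives its uniqueness, and also
$$\operatorname{osc}(u|I^n)\le2\sum_{k\ge n}K_k\beta_k .$$
The case $n=0$ bounds $\|u\|_\infty$.

(b) Given $y\in Y$, correct its primitive $\int_0^xy$ by (3) with $b=0$, and apply (a). This defines $Q$. By (a), the map $u\mapsto u\circ F-u$ identifies $\ker\Delta$ with $\{\omega\in\mathbb R^d:\partial\omega=0,\ \Xi\omega=0\}=H_0^-$.

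(c) Put $\varphi=u\circ F-u$, normalized as above, and let $i<q^n_\alpha$. On $I^n_\alpha$, the function $u\circ F^i-u$ is a sum over $k<n$ of at most $K_k$ terms of the form $S_k\varphi\circ F^j$. In each term, $J'=F^jI^n_\alpha$ is a floor of $\mathcal P_n$ inside $I^k$.

The variation of $S_k\varphi$ on $J'$ is the integral of $|E_kD\varphi|$ over the columns of level $k$ based in $J'$. By (5), their union has measure at most $\eta_{k,n}$. The Cauchy–Schwarz inequality gives
$$\operatorname{osc}_nu\le2\sum_{k\ge n}K_k\beta_k+\sum_{k<n}K_k\,\eta_{k,n}^{1/2}\,y_k. \tag{12}$$
The first sum decays exponentially by (11). In the second, $K_ky_k\le Ce^{-\delta k/2}$, which handles the terms with $k>\sigma n/2$. For the other terms, $\tau(k,n)\ge\sigma n/2-C$, so $\eta_{k,n}$ is exponentially small. Compactness follows from the Arzelà–Ascoli theorem.

(d) By the elementary facts above, the functions $(I-E_n)f$ with $f$ smooth and $n\geq0$ are dense in $Y$. Each has zero mean and bounded variation. So it is an $L^2$ limit of smooth zero-mean functions with bounded $BV$ norms. By Lemma 5(a) and dominated convergence, this convergence also holds in $Y$. ∎

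The next lemma is needed only for Theorem C.

**Lemma 7.** *Let $T_*$ have bounded type. Let $\mathcal A$ be the Banach algebra of continuous functions with finite norm $\|f\|_\infty+\sum_ne^{\delta n}\operatorname{osc}_nf$. Then*
$$\|u\|_{\mathcal A}\le C\|u\|_{\mathcal U},\qquad \Big\|f-\int f\Big\|_Y\le C\|f\|_{\mathcal A}.$$

*Proof.* Now $K_n=K$ and $\eta_{k,n}\le\rho^{n-k}$. Multiply (12) and the first inequality of (11) by $e^{\delta n}$ and sum over $n$. By the choice of $\delta$, this gives the first bound.

For the second, expand $f-\int f=\sum_{m\ge0}f_m$ in martingale differences for the partitions $\mathcal P_m$. Then $\|f_0\|_\infty\le2\|f\|_\infty$, and $\|f_m\|_\infty\le\operatorname{osc}_{m-1}f$ for $m\ge1$. Lemma 5(b) gives $\|f_m\|_Y\le Ce^{\delta m}\|f_m\|_\infty$. Sum over $m$. ∎

## 6. Rigidity with uniform bounds

For continuous $u$ put
$$h_u(x)=\int_0^xe^u\Big/\int_0^1e^u .$$

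**Proposition 8.** *Let $\sum b_j=0$ and $r\ge2+\nu$.*

(a) *$W^r_b$ is the $C^1$ conjugacy class of $G_b$ in $\mathcal X^r$, and $G_0=T_*$. The conjugacy $h_T$ with $Th_T=h_TG_b$ is unique. On the floors of $G_b$ it satisfies*
$$\|\log Dh_T\|_\infty\le C,\qquad\operatorname{osc}_n\log Dh_T\le Ce^{-\delta_1n}. \tag{13}$$
*The constants depend only on a bound for $\|\log DT\|_\infty+\|NT\|_{C^\nu}$.*

(b) *$W_b^r$ is closed in $\mathcal X^r$.*

(c) *Fix $F\in W_b^r$ and $R>\|\log DF\|_{BV}$, and construct $\mathcal U$ over $F$. For $T\in W^r_b$ write $h_Th_F^{-1}=h_u$ with $\int u=0$. Then $u\in\mathcal U$ for $T$ near $F$, and $\|u\|_{\mathcal U}\to0$ as $T\to F$.*

*Proof.* (a) The map $G_b$ is affine. Let $\omega$ be its vector of log-slopes. We first show that no other affine exchange has the same path and slopes; compare [Tr]. The length vectors of the induced maps satisfy $\lambda^n=B_n\lambda^{n+1}$, where the positive matrices $B_n$ depend only on $\omega$ and the path. For $n\in\mathcal G$ their entries lie in a fixed compact subset of $(0,\infty)$, by Lemma 2(c). Contraction of the Hilbert projective metric therefore determines $\lambda^0$. In particular $G_0=T_*$.

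Let $T\in W_b^r$, and apply §§4–5 with $T$ in place of $F$. Since $\int NT=0$, Lemma 5(a) and (6) give $\|NT\|_Y\le C$ and
$$\operatorname{Var}\log DT_n\le Ce^{-\gamma n}. \tag{14}$$
By (2), both $\partial$ and $\Xi$ vanish on $\omega-\log DT$. Lemma 6 gives $\omega-\log DT=v\circ T-v$ with $\|v\|_{\mathcal U}\le C$. Then $h_vTh_v^{-1}$ is affine with log-slopes $\omega$, so it equals $G_b$. Thus $h_T=h_v^{-1}$, and (13) follows from Lemma 6(c).

A conjugacy fixes $0$, whose orbit is dense, so it is unique. Conversely, a $C^1$ conjugacy preserves the path and the boundary, and changes each $\log DT_n$ by a uniformly bounded amount. So every $C^r$ map that is $C^1$ conjugate to $G_b$ lies in $W^r_b$.

(b) Along a sequence in $W^r_b$ that converges in $\mathcal X^r$, the functions $\log Dh_T$ are bounded and equicontinuous by (13). A limit of the $h_T$ conjugates $G_b$ to the limit map.

(c) The same compactness, together with uniqueness, shows that $h_T\to h_F$ in $C^1$. Hence $\|u\|_\infty\to0$. We have $u\circ F-u=\log DT\circ h_u-\log DF$, so $\Delta u=(NT\circ h_u)Dh_u-NF$ tends to $0$ uniformly.

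For $T$ near $F$, estimate (14) holds for both maps with the same $\gamma$. By (6), $\|E_n\Delta u\|_1\le Ce^{-\gamma n}$. By (10) and $2\delta<\gamma$, we conclude that $\|\Delta u\|_Y\le C\|\Delta u\|_\infty^{1/2}\to0$. ∎

By (13), the rescaled restriction of $h_T$ to $I^n$ tends exponentially fast to the identity in $C^1$. It conjugates the $n$-th renormalizations of $G_b$ and $T$. This proves Theorem A(1).

## 7. The manifold

**Proposition 9.** *Let $r>\ell+2+\nu$, let $F\in W^r_b$ with $\|\log DF\|_{BV}<R$, and put $c=\sum b_j$. Assume either that $c=0$, or that $T_*$ has bounded type and $|c|<\varepsilon(T_*,R,\nu)$. Then, on a neighbourhood of $F$ in $\mathcal X^r$, there are a $C^\ell$ submersion $\Phi$ to $\mathbb R^{d^*+s}$ and a $C^\ell$ map $T\mapsto u(T)\in\mathcal U$ such that, for $(T,u)$ near $(F,0)$,*
$$Th_u=h_uF\iff\Phi(T)=0\ \text{ and }\ u=u(T).$$

*Proof.* **Step 1: the equation.** Let $I_\alpha$ be the intervals of $F$, with left endpoints $l_\alpha$, and let $\phi_\alpha$ be the profiles of $T$. On $I_\alpha$ put
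$$Z_\alpha=\int_{I_\alpha}e^u,\qquad h_{u,\alpha}(x)=\frac1{Z_\alpha}\int_{l_\alpha}^xe^u,\qquad f(T,u)=\frac{N\phi_\alpha\circ h_{u,\alpha}}{Z_\alpha}.$$
Then $f(T,u)e^u=D(\log D\phi_\alpha\circ h_{u,\alpha})$. This function has integral $c(T)$, and $f(F,0)=NF$. Define
$$M(u,f)=\Big(f-\frac{\int fe^u}{\int e^u}\Big)e^u,$$
$$\Psi(T,u)=\Big(\Delta u+NF-c\,Dh_u-M(u,f(T,u)),\ \ a(T)-h_u(a(F)),\ \ c(T)-c\Big).$$
If $c(T)=c$, the first component equals
$$\Delta u+NF-D(\log D\phi_\alpha\circ h_{u,\alpha}). \tag{15}$$
If $a(T)=h_u(a(F))$, then (15) is the logarithmic derivative of $D(h_uF)/D(Th_u)$.

So if $\Psi=0$, the maps $h_uF$ and $Th_u$ have proportional derivatives on each $I_\alpha$ and the same endpoint values. Hence they are equal. Conversely, if $Th_u=h_uF$, then the endpoints match and (15) vanishes. Integrating (15) gives $c(T)=c$. Thus
$$\Psi(T,u)=0\iff Th_u=h_uF.$$

**Step 2: $\Psi$ is $C^\ell$ with values in $Y\times\mathbb R^{2d-1}$.** Here $C^\nu$ denotes the piecewise Hölder space. For $u$ in a small ball of complexified $\mathcal U$ and $f\in C^\nu$, the map $M$ is holomorphic into $L^2$. By Lemma 5(a),
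$$\|E_nM(u,f)\|_2\le Ce^{-\gamma n}\|f\|_{C^\nu}.$$
Since $2\delta<\gamma$, the holomorphic maps $(I-E_n)M$ converge to $M$ locally uniformly in $Y_{2\delta}$. So $M$ is holomorphic into $Y_{2\delta}$.

The maps $u\mapsto h_{u,\alpha}$ from $C^0$ to $C^1$, and $\phi\mapsto N\phi$ from $\mathrm{Diff}^r_+$ to $C^{r-2}$, are analytic. Choose $\nu'\in(\nu,1)$ with $\ell+\nu'\le r-2$. For $j\le\ell$, and for $h,h'$ in a bounded subset of $C^1$, interpolation between $C^0$ and $C^{\nu'}$ gives
$$\|D^j\psi\circ h-D^j\psi\circ h'\|_{C^\nu}\le C\|\psi\|_{C^{r-2}}\|h-h'\|_\infty^{\nu'-\nu}.$$
By Taylor's formula, $(\psi,h)\mapsto\psi\circ h$ is therefore $C^\ell$ from $C^{r-2}\times C^1$ to $C^\nu$. So $f$ is $C^\ell$ from $\mathcal X^r\times C^0$ to $C^\nu$.

Finally, write $NF-cDh_u=(NF-c)-c(Dh_u-1)$. The first term lies in $Y$ by Lemma 5(a). The second vanishes if $c=0$. Otherwise it is holomorphic from $\mathcal U$ to $Y$ near $0$, by Lemma 7.

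**Step 3: $L=\partial_u\Psi(F,0)$ is Fredholm of index $-(d^*+s)$.** The first component of $L$ is $v\mapsto\Delta v-cv-\mathcal Kv$, where $\mathcal K$ is the derivative at $0$ of $u\mapsto M(u,f(F,u))$.

By Step 2, $\mathcal K$ is bounded from $\mathcal U$ to $Y_{2\delta}$, and also from $C^0$ to $L^2$. By Lemma 6(c), each operator $(I-E_n)\mathcal K:\mathcal U\to Y$ is compact. Also $\|E_n\mathcal K\|_{\mathcal U\to Y}\to0$. So $\mathcal K:\mathcal U\to Y$ is compact.

By Lemma 6(b), $\Delta$ is Fredholm of index $g$. If $c\neq0$, Lemma 7 gives $\|Q\|_{Y\to Y}\le C$, and we take $\varepsilon=1/C$. Then $(\Delta-c)Q=I-cQ$ is invertible, so $\Delta-c$ also has index $g$. Therefore
$$\operatorname{ind}L=g-(2d-1)=-(d^*+s).$$

**Step 4: $L$ is injective.** Let $Lv=0$, and put $w(x)=\int_0^xv$. This is the variation of $h_u$. By the second component of $L$, it vanishes at all endpoints of both partitions of $F$. Hence the variation of $h_{u,\alpha}$ is $w/|I_\alpha|$. Linearizing (15), we see that $v\circ F-v-NF\,w$ equals a constant $t_\alpha$ on $I_\alpha$. It follows that
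$$D(w\circ F-DF\,w)=t_\alpha DF .$$
Since $w\circ F-DF\,w$ vanishes at both ends of $I_\alpha$, we get $t_\alpha=0$ and $w\circ F=DF\,w$. So $w$ vanishes on the dense orbit of $0$, and $v=0$.

**Step 5: $\partial_T\Psi(F,0)$ has dense range.** Describe a tangent vector by $(\dot a,y)$, where $y$ is the corresponding variation of $f(T,0)$. The map $\phi\mapsto N\phi$ is a diffeomorphism onto $C^{r-2}$, so $y$ can be any piecewise $C^{r-2}$ function. We have
$$\partial_T\Psi(\dot a,y)=\Big(\int y-y,\ \dot a,\ \int y\Big). \tag{16}$$
The range is dense by Lemma 6(d).

**Step 6: conclusion.** By Steps 3 and 4, $L$ is an isomorphism onto a closed subspace of codimension $d^*+s$. Let $\Pi$ be a bounded projection onto that subspace. The implicit function theorem gives a locally unique $C^\ell$ solution $u(T)$ of $\Pi\Psi(T,u)=0$. Put
$$\Phi(T)=(I-\Pi)\Psi(T,u(T))\in\ker\Pi\cong\mathbb R^{d^*+s}.$$
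Then $D\Phi(F)=(I-\Pi)\partial_T\Psi(F,0)$. By Step 5 it has dense range in a finite-dimensional space, so it is onto. ∎

**Proof of Theorem A(2).** Choose $\nu<\min(1,r-\ell-2)$ and let $F\in W^r_b$. Zeros of $\Phi$ are $C^1$ conjugate to $F$, so they lie in $W_b^r$. By Proposition 8(c), every element of $W^r_b$ near $F$ is a zero of $\Phi$. Hence $W^r_b$ is an embedded submanifold of codimension $d^*+s$ in $\mathcal X^r$, and so of codimension $d^*$ in $\mathcal X^r_b$. It is closed by Proposition 8(b). Finally, $h_T=h_{u(T)}\circ h_F$ is a $C^\ell$ function of $T$. ∎

**Proof of Theorem A(3).** The set is nonempty because it contains $G_b$. Let $F$ be one of its points. For complex $T\in\mathcal M$ near $F$, the functions $N\phi_\alpha$ are bounded and holomorphic on a fixed neighbourhood of $[0,1]$, and they depend holomorphically on $T$. For small complex $u$, the maps $h_{u,\alpha}$ take values in a smaller neighbourhood. So $\Psi$ is holomorphic in $(T,u)$. Steps 1, 3 and 4 are unchanged, with the conjugacy equation read branch by branch.

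Step 5 also persists. Affine variations of the branches, together with variations of the endpoints, realize every $\dot a$. Polynomial variations vanishing at the endpoints have $\dot a=0$, and the corresponding $y$ approximate every smooth function in the piecewise $C^1$ norm. By (16) and Lemmas 5(a) and 6(d), the range is still dense.

So $\Phi$ is a holomorphic submersion and $u(T)$ is holomorphic. With $\Pi$ real, both are real at real points. As above, the real zeros of $\Phi$ are exactly the real points of the class near $F$.

Let $T$ be a complex zero of $\Phi$. The map $h=h_{u(T)}$ has $\operatorname{Re}Dh>0$, so it is a $C^1$ embedding of $[0,1]$ in $\mathbb C$ fixing $0$ and $1$. It satisfies $Th=hF$, which also shows that $T\in\mathcal M_b$. ∎

**Proof of Theorem A(4).** In both cases the floors of $\mathcal P_n$, for any map in the class, have length at least $e^{-C(n+1)}$. For bounded type this follows from Lemma 3. For $T_*$, condition (D1) gives
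$$|I^n_\alpha|\ge|I^{n+1}|\ge\|A_{0,n+1}\|^{-1},$$
and the bound passes to $C^1$ conjugates of $T_*$.

Two points at distance at most $e^{-C(n+1)}$ therefore lie in the same floor or in adjacent floors. So a continuous function with $\operatorname{osc}_n=O(e^{-\delta_1n})$ is Hölder. Apply this to (13) and to Lemma 6(c). ∎

**Proof of Theorem C.** Lemma 4 provides $G_b$. The submanifold is the set $\Phi^{-1}(0)$ of Proposition 9. The analytic and Hölder statements are proved as in the two preceding proofs.

Suppose that $T$ is near $F$ and $Th_u=h_uF$, with $u$ small in $C^\nu$. Then $\Delta u=f(T,u)e^u-NF$ is small in $C^\nu$. It has zero mean, because the boundary is a conjugacy invariant. By Lemma 5(a), $u$ is small in $\mathcal U$, so $\Phi(T)=0$. ∎

## 8. Proof of Corollary B

Let $\mathcal D_\zeta\subset\mathcal X^r_0$ be the Banach manifold of maps that have the partitions of $T_*$ and equal $T_*$ within distance $\zeta$ of the endpoints. By Theorem A, it suffices to show that $\mathcal D_\zeta$ is transverse to $W_0^r$ in $\mathcal X^r_0$ at $T_*$, for small $\zeta$. Take $\Phi$ from Proposition 9 with $F=T_*$.

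Let $(\dot a,y)$ be tangent to $\mathcal X_0^r$. Let $\xi$ be the corresponding variation of $\log DT$ at the $2d$ endpoints of the $I_\alpha$. Then $\partial\xi=0$.

Let $w$ be smooth, with $w(0)=w(1)=0$. Conjugating $T_*$ by $\mathrm{id}+tw$ gives a vector in $\ker D\Phi$. Its endpoint variation is $w(a(T_*))$, and its variation of $\log DT$ at an endpoint $x$ is $Dw(T_*x)-Dw(x)$.

Since $T_*$ has no connections, the points $0$, $1$ and the entries of $a(T_*)$ are distinct. So the values of $w$ at the entries of $a(T_*)$, and of $Dw$ at all these points, can be chosen freely. Join each endpoint of each $I_\alpha$ to its image under that branch. The resulting graph is the union of the $s$ cycles that define $\partial$. The condition $\partial\xi=0$ says that $\xi$ has zero signed sum around each cycle. We can therefore choose $w$ to reproduce both $\dot a$ and $\xi$.

After subtracting this vector, we may assume that $\dot a=0$ and that the variations of the profiles vanish, together with their first derivatives, at $0$ and $1$. At $T_*$, the function $y$ is a rescaled second derivative of these variations. Hence
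$$\int_{I_\alpha}y\,dx=\int_{I_\alpha}xy\,dx=0\qquad\text{for all }\alpha. \tag{17}$$

Cut off $y$ near the endpoints and mollify. Then restore (17) by adding small multiples of two fixed bump functions in each $I_\alpha$. This gives smooth functions $y_m\to y$ in $L^2$ that have bounded $BV$ norms, satisfy (17), and vanish near the endpoints. By (17), each $(0,y_m)$ is tangent to some $\mathcal D_\zeta$.

As in Lemma 6(d), $y_m\to y$ in $Y$. By (16), $D\Phi(0,y_m)\to D\Phi(0,y)$. So, as $\zeta$ decreases, the images under $D\Phi$ of the tangent spaces of $\mathcal D_\zeta$ increase to a dense subspace of the image of the tangent space of $\mathcal X_0^r$. That image is finite-dimensional, so equality holds for small $\zeta$. This is the required transversality.

The conjugacies tend to the identity in $C^1$ by Proposition 8(c). ∎

## References

[BT] P. Berk, F. Trujillo, *Rigidity for piecewise smooth circle homeomorphisms and certain GIETs*, arXiv:2210.14886.

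[Fo] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).

[FMM] G. Forni, S. Marmi, C. Matheus, *Cohomological equation and local conjugacy class of Diophantine interval exchange maps*, arXiv:1712.02509.

[Gh] S. Ghazouani, *Local rigidity for periodic generalised interval exchange transformations*, Invent. Math. 226 (2021).

[GU1] S. Ghazouani, C. Ulcigrai, *A priori bounds for GIETs, affine shadows and rigidity of foliations in genus two*, Publ. Math. IHÉS 138 (2023).

[GU2] S. Ghazouani, C. Ulcigrai, *Regularity of conjugacies of linearizable generalized interval exchange transformations*, arXiv:2304.06628.

[GGY] N. Goncharuk, I. Gorbovickis, M. Yampolsky, *Renormalization and rigidity of analytic non-linear interval exchange transformations*, arXiv:2609.14851.

[MMY0] S. Marmi, P. Moussa, J.-C. Yoccoz, *The cohomological equation for Roth-type interval exchange maps*, J. Amer. Math. Soc. 18 (2005).

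[MMY] S. Marmi, P. Moussa, J.-C. Yoccoz, *Linearization of generalized interval exchange maps*, Ann. of Math. 176 (2012).

[Tr] F. Trujillo, *On the uniqueness of affine IETs semi-conjugated to IETs*, arXiv:2411.06419.

[Zo] A. Zorich, *Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents*, Ann. Inst. Fourier 46 (1996).
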